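# Analytic torsion forms without Novikov–Shubin or determinant class hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** So and Su constructed an analytic torsion form over a crossed product, with a transgression formula and a Riemann–Roch–Grothendieck theorem, assuming positive Novikov–Shubin invariants. We remove this assumption. Modulo closed 0-forms, the torsion form always exists, is smooth, and satisfies the transgression formula. The same holds for families of normal coverings and for every Riemannian foliation of a closed manifold. We also prove that normalized higher torsion forms of finite coverings converge to the higher $L^2$-torsion forms.

## 1. Introduction

### Previous results

Bismut and Lott [BL] defined analytic torsion forms for bundles with closed fibres. For noncompact fibres, the defining integral may diverge at $t=\infty$. The best previous results known to me are these.

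- Heitsch and Lazarov [HL] treat foliations whose strong Novikov–Shubin invariants exceed three times the codimension.
- Azzali, Goette and Schick [AGS] treat families of normal coverings, allowing Hilbert module coefficients. They obtain the large time limit and the cohomological index theorem unconditionally. Their torsion form requires either positive Novikov–Shubin invariants, or determinant class together with $L^2$-acyclicity. Their transgression formula holds in the weak sense.
- So and Su prove smoothness [SS1] and treat crossed products [SS2, Theorem 5.8 and Corollary 5.10]. Both papers assume positive Novikov–Shubin invariants.

We show, for flat bundles of finite rank, that a spectral condition is needed only for a closed form of degree zero, which does not enter the transgression formula.

### Setting

Let $\mathcal G\rightrightarrows B$ be a second countable Hausdorff étale groupoid preserving a Riemannian metric on the $q$-manifold $B$. Let it act freely, properly and cocompactly on a manifold $M$. The anchor $\pi:M\to B$ is a surjective submersion with connected $n$-dimensional fibres $Z_x$. Write $p:M\to M_0=M/\mathcal G$.

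Fix an invariant fibre metric, an invariant horizontal distribution along which all paths in $B$ lift, and a flat complex vector bundle $F\to M_0$ with an arbitrary Hermitian metric. Then $M_0$ carries a Riemannian foliation with a bundle-like metric. The main examples are:

1. $\mathcal G=B\rtimes G$ with $B$ closed. This is the setting of [SS2].
2. A bundle of groups over a closed manifold, giving families of normal coverings.
3. The holonomy groupoid of any Riemannian foliation of a closed manifold, restricted to a complete transversal (see [W]).

Choose $0\le\chi\in C_c^\infty(M)$ with $p_!\chi=1$, where $p_!$ denotes summation over preimages. The Haefliger forms are
$$\mathcal A=\Omega_c(B)\big/\,\overline{\{r_!\eta-s_!\eta:\eta\in\Omega_c(\mathcal G)\}},$$
where $r,s$ are the range and source maps. In example 2, $\mathcal A=\Omega(B)$ with the $C^\infty$ topology. Put
$$\widetilde{\mathcal A}=\mathcal A/\ker(d|_{\mathcal A^0}).$$
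This changes nothing in positive degrees, and $d:\widetilde{\mathcal A}\to\mathcal A$ is well defined. Estimates in these spaces are meant in every continuous seminorm. A superscript $[k]$ denotes the component of degree $k$.

For an invariant family $A$ of operators with smooth kernel, put
$$\operatorname{Str}_\chi A(x)=\int_{Z_x}\chi(z)\operatorname{str}A(z,z)\,dz,$$
and let $\operatorname{Str}A$ be its class in $\mathcal A$.

On $\mathcal H_x=L^2(Z_x;\Lambda T^*Z\otimes F)$ we have the flat superconnections of [BL],
$$A'_t=\sqrt t\,d_Z+\nabla+t^{-1/2}\iota_\Theta,\qquad A''_t=\sqrt t\,d_Z^*+\nabla^*-t^{-1/2}\Theta\wedge .$$
Write
$$X_t=\tfrac12(A''_t-A'_t)=\sqrt t\,V+W_t,\qquad V=\tfrac12(d_Z^*-d_Z),\qquad \omega=\tfrac12(\nabla^*-\nabla).$$
Thus $W_t=\omega+O(t^{-1/2})$ is a bundle endomorphism of positive form degree on $B$.

Let $\Delta=-4V^2$, let $P$ be the orthogonal projection onto $\ker\Delta$, and let $N$ be the vertical degree operator. Put $f(\zeta)=\zeta e^{\zeta^2}$ and $\psi=\nabla^{F,*}-\nabla^F$. Omitting the usual powers of $2\pi i$, define
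$$\alpha_t=\operatorname{Str}f(X_t),\qquad \alpha_0=\Big[\int_Z\chi\,e(TZ)\operatorname{tr}f(\psi/2)\Big],\qquad \alpha_\infty=\operatorname{Str}f(P\omega P),$$
$$\beta_t=\tfrac12\operatorname{Str}Nf'(X_t),\qquad \beta_0=\tfrac n4\operatorname{rk}F\Big[\int_Z\chi\,e(TZ)\Big],\qquad \beta_\infty=\tfrac12\operatorname{Str}NP.$$
Here $e(TZ)$ is the Euler form, and $\alpha_\infty$ is the characteristic form of the flat bundle $\ker\Delta$. With $w(t)=(1-t/2)e^{-t/4}$, the torsion form is
$$\mathcal T=-\int_0^\infty\big(\beta_t-\beta_\infty-(\beta_0-\beta_\infty)w(t)\big)\frac{dt}t.\tag{1}$$

Since the volume of $B$ is invariant,
$$\tau(A)=\int_B\operatorname{Tr}(\chi^{1/2}A_x\chi^{1/2})\,dx$$
is a faithful normal semifinite trace on bounded measurable invariant families [C]. Let $\nu(I)=\tau(1_I(\Delta))$, so that $\nu([0,1])<\infty$. For $t\ge1$ put
$$\rho(t)=t^{-1/2}+\int_{(0,1]}\frac{\sqrt{t\lambda}}{1+t\lambda}\,d\nu(\lambda),\qquad \sigma(t)=t^{-1/2}+\int_{(0,1]}\frac{d\nu(\lambda)}{\sqrt{1+t\lambda}}.$$
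Then $\rho\le\sigma$ and $\sigma(t)\to0$. By Fubini's theorem, however $\nu$ behaves near zero,
$$\int_T^\infty\rho(t)\frac{dt}t\le \frac2{\sqrt T}+\int_{(0,1]}\min\Big(\pi,\frac2{\sqrt{T\lambda}}\Big)d\nu(\lambda)<\infty.\tag{2}$$

*Determinant class* means $\int_{(0,1]}|\log\lambda|\,d\nu<\infty$. It follows from positivity of the Novikov–Shubin invariants, and it implies $\int_1^\infty\sigma(t)\,dt/t<\infty$.

### New results

**Theorem A.** *The following hold with no spectral hypothesis.*

1. *As $t\to\infty$, $\alpha_t=\alpha_\infty+O(\sigma(t))$ and $\beta_t=\beta_\infty+O(\sigma(t))$ in $\mathcal A$.*
2. *In $\widetilde{\mathcal A}$ we have $\beta_t=O(\rho(t))$, and (1) converges absolutely. In particular, all components of $\mathcal T$ of positive degree exist and are smooth.*
3. *We have $d\mathcal T=\alpha_0-\alpha_\infty$. Hence $[\alpha_\infty]=[\alpha_0]$ in $H^*(\mathcal A)$.*

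*Under determinant class alone, (1) converges absolutely in $\mathcal A$.*

The objects in the next theorem are recalled in Section 5. For finite $G$ the fibres are compact, so there is no hypothesis to remove.

**Theorem B.** *In the setting of [SS2], let $G$ be infinite and make no spectral hypothesis. The integral defining the noncommutative torsion form $T$ converges absolutely in $\Omega_{\ell^2}(B\rtimes G)_{\rm Ab}$ modulo closed forms of bidegree $(0,0)$. It therefore converges in $\widetilde\Omega_{\ell^2}(B\rtimes G)_{\rm Ab}$. Moreover, in $\Omega_{\ell^2}(B\rtimes G)_{\rm Ab}$,*
$$(d+d_B)T=\int_Z\chi\,e(TZ)\int_0^1\operatorname{tr}\big(\psi e^{-(r\nabla^F+(1-r)\nabla^{F,*}+\nabla^G)^2}\big)dr-\operatorname{CS}^{\ker\Delta}.\tag{3}$$
*Thus the Riemann–Roch–Grothendieck theorem of [SS2] holds unconditionally. Under determinant class, $T$ converges without taking the quotient.*

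We deduce Theorem B from Theorem A by showing that, for infinite $G$, the target space of [SS2] vanishes in positive noncommutative degree. We make no claim about finer completions.

**Theorem C.** *In example 1, let $G$ act trivially on $B$. Let $G_1\supset G_2\supset\cdots$ be normal subgroups of finite index with trivial intersection. Then the Bismut–Lott torsion forms of $M/G_i\to B$ satisfy*
$$\frac{\mathcal T_{\rm BL}(M/G_i)^{[k]}}{[G:G_i]}\longrightarrow\mathcal T^{[k]}\quad\text{in }C^\infty,\qquad\text{for every }k>0.$$
*For $k=0$ this holds modulo locally constant functions.*

The omitted constant is the subject of Lück's approximation conjecture for analytic torsion [L], which we do not address. The related approximation conjecture for determinants was recently disproved by Kammeyer [K]. Section 7 shows that the quotient by closed 0-forms in Theorems A and B is necessary.

The idea is to compare the superconnection heat operator with an expression in $e^{-t\Delta/4}$, instead of with its limit. The operator $e^{-t\Delta/4}$ is idempotent up to an error $O(\rho)$, with all transverse derivatives, and this error is always integrable by (2). The remaining terms of positive degree are supercommutators.

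## 2. Preliminaries

**Lemma 1.** *The space $\mathcal A$ is Fréchet, and $d:\widetilde{\mathcal A}^0\to\mathcal A^1$ is a topological embedding.*

*Proof.* For a horizontal form $u$ on $M_0$, put $\langle u\rangle=[\int_Z\chi\,p^*u\,dz]$. For a compactly supported horizontal form $\phi$ on $M$,
$$\Big[\int_Z\phi\,dz\Big]=\langle p_!\phi\rangle.\tag{4}$$
Indeed, the two sides are represented by $s_!\eta$ and $r_!\eta$, where $\eta(\gamma)=\int_{Z_{r(\gamma)}}\chi(z)\phi(z\gamma)\,dz$.

Let $\Delta_0$ be the leafwise Laplacian on horizontal forms. By the leafwise Hodge theorem of Álvarez López and Kordyukov [AK], the smooth horizontal forms split topologically as $\Omega_{\rm bas}\oplus\overline{\operatorname{im}\Delta_0}$. Here $\Omega_{\rm bas}$ consists of the basic forms, which correspond to invariant forms on $B$. Let $\Pi$ be the projection onto it. Integration by parts and (4) give
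$$\langle\Delta_0u\rangle=\langle(\Delta_0p_!\chi)u\rangle=0.$$
Hence $\langle u\rangle=\langle\Pi u\rangle$.

For an invariant form $\xi$ on $B$, the functional $[\eta]\mapsto\int_B(\eta,\xi)$ is well defined on $\mathcal A$. It sends $\langle u\rangle$ to $(u,\xi)_{L^2(M_0)}$. So $\langle\cdot\rangle$ is injective on $\Omega_{\rm bas}$.

Choose $\varphi\in C^\infty(M)$ with $\pi$-proper support and fibre integral $1$. By (4), the continuous map $\eta\mapsto\Pi p_!(\varphi\,\pi^*\eta)$ induces an inverse to $\langle\cdot\rangle$. Thus $\mathcal A\cong\Omega_{\rm bas}$ topologically.

Let $\kappa$ be the basic 1-form with $\langle\kappa\rangle=d\langle1\rangle$. For basic functions $u$, the Leibniz rule gives $d\langle u\rangle=\langle du+u\kappa\rangle$. On the closed manifold $M_0$, the operator $d+\kappa$ on functions has injective symbol, hence finite-dimensional kernel and closed range. It therefore maps the closed subspace $\Omega^0_{\rm bas}$ onto a closed subspace. Apply the open mapping theorem. ∎

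Let $\mathcal S$ be the span of the functions $\zeta^ke^{a\zeta^2}$, with $k\ge0$ and $a>0$. We use three standard finite-time facts. None involves a spectral hypothesis.

**(F1) Heat kernels** [H, GL]. For $h\in\mathcal S$, the operators $h(X_t)$ and $h(\sqrt tV)$ have invariant kernels that are smooth on $(0,\infty)\times M\times_BM$. On bounded time intervals, each covariant derivative is bounded by $Ct^{-a}e^{-c\operatorname{dist}(z,z')^2/t}$ for some $a,c,C>0$. The fibres have uniformly bounded geometry, hence at most exponential volume growth.

**(F2) Trace property** [H, GL]. On the algebra generated by these smoothing operators and their products with invariant fibrewise differential operators, $\operatorname{Str}$ vanishes on supercommutators. Also $d\operatorname{Str}A=\frac12\operatorname{Str}[A_t'+A_t'',A]$. In particular, Duhamel's formula gives
$$\alpha_t^{[1]}=\operatorname{Str}\big(\omega f'(\sqrt tV)\big).$$

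**(F3) Local index theory** ([BL, Theorems 3.16, 3.20, 3.21]; see [HL] for Haefliger forms). We have $t\partial_t\alpha_t=d\beta_t$. As $t\to0$,
$$\alpha_t=\alpha_0+O(\sqrt t),\qquad \beta_t=\beta_0+O(\sqrt t).$$

The proofs in [BL] apply unchanged in our setting. The expansion of $\alpha_t$ is a local computation on the diagonal, and $\alpha_t$ is closed by (F2). The other two assertions follow by applying these facts to $M\times\mathbb R_+\to B\times\mathbb R_+$ with fibre metric $g^{TZ}/s$, and taking the coefficient of $ds$.

Since $\alpha_t$ converges as $t\to0$ and $t\partial_t\alpha_t\to d\beta_0$, we have $d\beta_0=0$.

## 3. The large time estimate

Fix $m\ge0$. Throughout this section $t\ge1$, and constants are independent of $t$.

### 3.1. Jets

For $x\in B$ and small $v\in T_xB$, identify $Z_{\exp_xv}$ with $Z_x$ by horizontal transport along the radial geodesic. Identify $F$ and $\Lambda T^*B$ by parallel transport. A family $A$ then becomes a function $A(v)$ with values in operators on a fixed space. Write $A^\circ=A(0)$.

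Since $F$ is flat, $d_Z$ becomes a constant operator $d$. The inner product becomes $\langle Q(v)\cdot,\cdot\rangle$, with $Q(0)=1$. Therefore
$$V(v)=\tfrac12\big(Q(v)^{-1}d^*Q(v)-d\big).$$
The operators $Q(v)^{\pm1}$ and $W_t(v)$ are bundle endomorphisms. All their $v$-derivatives are uniformly bounded, because the transport covers the horizontal geodesic flow of the compact manifold $M_0$.

Call an invariant family *regular* if, for every $x$, $A(v)$ is smooth in operator norm near $0$. Let $J_x$ be the finite-dimensional algebra of $\Lambda T_x^*B$-valued polynomials on $T_xB$, modulo terms of polynomial degree greater than $m$. The Taylor polynomial of $A(v)$ acts on $J_x\hat\otimes\mathcal H_x$ by multiplication. Denote the resulting family by $\hat A$. The map $A\mapsto\hat A$ is multiplicative.

Let $\mathcal M$ be the von Neumann algebra of bounded measurable invariant families on $J\hat\otimes\mathcal H$, with trace $\tau$ and norms $\|A\|_\ell=\tau(|A|^\ell)^{1/\ell}$. Families on $\mathcal H$ embed in $\mathcal M$ as constant polynomials, which multiplies their traces by $\dim J$. We also use
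$$\|A\|_*=\inf\{\|A_1\|_1+\|A_2\|:A=A_1+A_2\}.$$
From the definition,
$$\|UAU'\|_*\le\|U\|\|A\|_*\|U'\|,\qquad \|AU\|_1,\ \|UA\|_1\le\|A\|_*\big(\|U\|+\|U\|_1\big).\tag{5}$$

**Lemma 2.** *If $A$ is regular, has a smooth kernel, and $\hat A\in\mathcal M$, then*
$$\|\operatorname{Str}_\chi A\|_{W^{m,1}(B)}\le C\|\hat A\|_1.$$

*Proof.* Assume $\|\hat A\|_1<\infty$. Let $k(v;z,z')$ be the kernel of $A(v)$ with respect to the fixed measure on $Z_x$. The kernel $\hat k$ of $\hat A_x$ is its Taylor polynomial, and
$$\operatorname{Str}_\chi A(\exp_xv)=\int_{Z_x}\chi(v;z)\operatorname{str}k(v;z,z)\,dz.$$
So the derivatives of $\operatorname{Str}_\chi A$ of order at most $m$ at $x$ are bounded by $C\int_{Z_x\cap\operatorname{supp}\chi}|\hat k(z,z)|\,dz$. The map $\operatorname{supp}\chi\to M_0$ has bounded multiplicity. Integration over $B$ therefore bounds the Sobolev norm by $C\int_{M_0}|\hat k(z,z)|$.

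Let $u$ be a continuous invariant bundle endomorphism. For almost every $x$, the operator $\chi^{1/2}u\hat A_x\chi^{1/2}$ is trace class with continuous kernel. Hence
$$\Big|\int_{M_0}\operatorname{tr}\big(u\,\hat k(z,z)\big)\Big|=|\tau(u\hat A)|\le\|u\|\|\hat A\|_1.$$
Take the supremum over $\|u\|\le1$. ∎

The forms $\operatorname{Str}_\chi A$ have support in a fixed compact set. By Sobolev embedding, bounds on $\|\hat A\|_1$ for all $m$ give the same bounds on $\operatorname{Str}A$ in $\mathcal A$.

### 3.2. An exact formula for the resolvent

Put $R=(1-\sqrt tV)^{-1}$. Let $\Pi_+$ and $\Pi_-$ be the orthogonal projections onto $\overline{\operatorname{im}d}$ and $\overline{\operatorname{im}d^*}$ at $v=0$. Define
$$a=1+(Q^{-1}-1)\Pi_-,\qquad b=1+\Pi_+(Q-1),\qquad c=a^{-1}b^{-1}-1.$$
These do not depend on $t$. For small $v$, both $a$ and $b$ are invertible and $\|c\|\le\frac12$. The use of Hodge projections to factor the variation of $d^*$ appears in infinitesimal form in [AK] and [SS2].

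**Lemma 3.** *For such $v$,*
$$R=b^{-1}(1+R^\circ c)^{-1}R^\circ a^{-1},\tag{6}$$
$$R^2-R=b^{-1}(1+R^\circ c)^{-1}\big((R^\circ)^2-R^\circ\big)(1+cR^\circ)^{-1}a^{-1},\tag{7}$$
$$R-P=b^{-1}(1+R^\circ c)^{-1}(R^\circ-P^\circ)(1+cP^\circ)^{-1}a^{-1}.\tag{8}$$
*The families $R$ and $P$ are regular, and for a sufficiently large integer $\ell$,*
$$\|\hat R\|+\|\hat R\|_\ell\le C,\qquad \|\hat R^2-\hat R\|_*\le C\rho(t),\qquad \|\hat R-\hat P\|_*\le C\sigma(t).\tag{9}$$

*Proof.* The fibres are complete, so $V^\circ$ is skew-adjoint on $\operatorname{dom}d\cap\operatorname{dom}d^*$. The range of $b-1$ lies in $\ker d$. The range of $b-Q=-(1-\Pi_+)(Q-1)$ lies in $\ker d^*$. Thus $db=d$ and $d^*b=d^*Q$, including domains. Also, $a$ equals $Q^{-1}$ on $\operatorname{im}d^*$ and $1$ on $\operatorname{im}d$. Hence
$$V=aV^\circ b,\qquad 1-\sqrt tV=a(1+c-\sqrt tV^\circ)b.$$
Since $\|R^\circ\|\le1$, inversion gives (6), and also
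$$R=b^{-1}R^\circ(1+cR^\circ)^{-1}a^{-1}.\tag{10}$$

Substituting $a^{-1}=(1+c)b$ in (6) gives
$$R-1=b^{-1}(1+R^\circ c)^{-1}(R^\circ-1)b.$$
Multiplying this by (10) gives (7).

As $t\to\infty$, $R\to P$ strongly. The Neumann series in (10) then gives $P=b^{-1}P^\circ(1+cP^\circ)^{-1}a^{-1}$. Subtracting this from (6) gives (8). These formulas also prove regularity.

The jets of the outer factors in (6)–(8) lie in $\mathcal M$ and are bounded independently of $t$. It remains to estimate the middle factors, which are constant in $v$.

We have $|R^\circ|\le(1+\Delta/4)^{-1/2}$. The right side has finite $\ell$-norm for large $\ell$, since $\tau(e^{-s\Delta})$ grows at most polynomially as $s\to0$. At a spectral value $\lambda>0$ of $\Delta$,
$$|(R^\circ)^2-R^\circ|=\frac{\sqrt{t\lambda}/2}{1+t\lambda/4},\qquad |R^\circ-P^\circ|=\frac1{\sqrt{1+t\lambda/4}}.$$
Both operators vanish on $\ker\Delta$. Use the trace norm on $0<\lambda\le1$ and the operator norm on $\lambda>1$. This gives (9). ∎

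### 3.3. The heat operator

Put $K=K_t=e^{-t\Delta/4}$. For $h(\zeta)=\sum h_j\zeta^j\in\mathcal S$, define
$$L(h)=h_0K+\sum_{j=1}^qh_j(K\omega K)^j.$$

**Proposition 4.** *The families $h(X_t)$ and $h(\sqrt tV)$ are regular, with uniformly bounded jets. The jets of*
$$h(X_t)-L(h)\qquad\text{and}\qquad h(\sqrt tV)-h(0)K$$
*have trace norm $O(\rho(t))$. The jet of $K-P$ has trace norm $O(\sigma(t))$.*

*Proof.* Steps 1–3 below also apply with $W_t$ and $\omega$ replaced by zero.

*Step 1: operator norms.* Let $\Gamma$ be the positively oriented boundary of the strip $|\operatorname{Re}\zeta|<1$. For $\zeta\in\Gamma$, put $R_\zeta=(\zeta-\sqrt tV)^{-1}$. Since $W_t$ has positive form degree,
$$h(X_t)=\frac1{2\pi i}\int_\Gamma h(\zeta)\sum_{j=0}^q(R_\zeta W_t)^jR_\zeta\,d\zeta.\tag{11}$$
The operators $V(v)$ are skew-adjoint for uniformly equivalent inner products, so $\|R_\zeta(v)\|\le C$. The resolvent identity gives
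$$R_\zeta=RS_\zeta,\qquad S_\zeta:=\big(1+(\zeta-1)R\big)^{-1}=1-(\zeta-1)R_\zeta.$$
In particular $\|S_\zeta(v)\|\le C|\zeta|$. Differentiating the inverse and using (6), we see that each $v$-derivative of $S_\zeta$ and $R_\zeta$ is bounded by a polynomial in $|\zeta|$, uniformly in $t$.

The function $h$ has Gaussian decay on $\Gamma$. We may therefore differentiate (11) under the integral sign. This proves regularity and the uniform bound on jets.

From now on all operators stand for their jets in $\mathcal M$.

*Step 2: trace norms.* By (9), the operator $U=(1-X_t)^{-1}=\sum_{j=0}^q(RW_t)^jR$ satisfies $\|U\|_\ell\le C$. We have $h(X_t)=U^\ell\tilde h(X_t)$, where $\tilde h=(1-\zeta)^\ell h\in\mathcal S$. Hölder's inequality gives
$$\|h(X_t)\|_1\le C.$$
The same bound holds for $h(\sqrt tV)$, hence for $K$ and $L(h)$.

*Step 3: approximation in $\|\cdot\|_*$.* Write $A\equiv A'$ if $\|A-A'\|_*=O(\rho)$. The identity
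$$R_\zeta-\zeta^{-1}R=(\zeta^{-1}-1)(R^2-R)S_\zeta$$
and (9) show that $R_\zeta\equiv\zeta^{-1}R$, with a constant polynomial in $|\zeta|$. Also $W_t\equiv\omega$. Substituting in (11) and using Cauchy's formula gives
$$h(X_t)\equiv\sum_{j=0}^qh_j(R\omega)^jR,\qquad h(\sqrt tV)\equiv h(0)R.$$
In particular $K\equiv R\equiv K^2$. Hence $h(X_t)\equiv L(h)$.

*Step 4: approximation in trace norm.* Suppose first that $k\in\mathcal S$ and $k(0)=0$. For small $\varepsilon>0$, write $k=k_1e^{\varepsilon\zeta^2}$ with $k_1\in\mathcal S$. Step 3 gives $k_1(\sqrt tV)\equiv0$. Step 2 and (5) then give
$$\|k(\sqrt tV)\|_1=O(\rho).$$
This proves the assertion about $h(\sqrt tV)-h(0)K$. In particular, $\|K^2-K\|_1=O(\rho)$.

Now factor $h=k_1k_2$ with $k_1,k_2\in\mathcal S$. Then
$$h(X_t)-L(k_1)L(k_2)=\big(k_1(X_t)-L(k_1)\big)k_2(X_t)+L(k_1)\big(k_2(X_t)-L(k_2)\big).$$
By Steps 2 and 3 and (5), this has trace norm $O(\rho)$. So does $L(k_1)L(k_2)-L(h)$, because it is a finite sum of bounded products, each containing a factor $K^2-K$.

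Finally, $K_t-P=K_{t/2}(K_{t/2}-P)$, and $K_{t/2}-P\equiv R-P$ by Step 3. Apply (9), (5) and $\rho\le\sigma$. ∎

## 4. Proof of Theorem A

We have $P=K_1PK_1$, and $P$ is regular. Together with (F1), this shows that $P$ and the powers of $P\omega P$ have smooth kernels. Lemma 2 therefore applies to all operators below.

By Proposition 4 and a telescoping sum, the jet of $(K\omega K)^j-(P\omega P)^j$ has trace norm $O(\sigma)$. Taking $h=f$ gives $\alpha_t=\alpha_\infty+O(\sigma)$.

The operator $Y=K\omega K$ is odd and commutes with $N$. For $j\ge1$,
$$NY^{2j}=\tfrac12[NY^{2j-1},Y].$$
By (F2), and then by letting $t\to\infty$,
$$\operatorname{Str}NY^{2j}=0,\qquad \operatorname{Str}N(P\omega P)^{2j}=0.\tag{12}$$
Since $f'$ is even and $f'(0)=1$, Proposition 4 now gives
$$\beta_t=\tfrac12\operatorname{Str}(NK_t)+O(\rho(t))\qquad\text{in }\mathcal A.\tag{13}$$
The first term has degree zero and equals $\beta_\infty+O(\sigma)$. This proves part 1, and shows that $\beta_t^{[k]}=O(\rho)$ for $k>0$.

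In degree zero, put $k(\zeta)=\frac12\zeta f''(\zeta)$. Then $k(0)=0$, so (F2), (F3) and Proposition 4 give
$$d\beta_t^{[0]}=t\partial_t\alpha_t^{[1]}=\operatorname{Str}\big(\omega\,k(\sqrt tV)\big)=O(\rho).$$
By Lemma 1, $\beta_t^{[0]}=O(\rho)$ in $\widetilde{\mathcal A}$. Letting $t\to\infty$ also gives $d\beta_\infty=0$.

Thus $\beta_0$ and $\beta_\infty$ vanish in $\widetilde{\mathcal A}$, where
$$\mathcal T=-\int_0^\infty\beta_t\,\frac{dt}t.$$
This converges absolutely at $0$ by (F3), and at $\infty$ by (2). That proves part 2. For part 3,
$$d\mathcal T=-\int_0^\infty\partial_t\alpha_t\,dt=\alpha_0-\alpha_\infty.$$
Under determinant class, $\int_1^\infty\sigma\,dt/t<\infty$, so part 1 and (F3) give convergence in $\mathcal A$. ∎

## 5. Proof of Theorem B

We recall the definitions of [SS2]. The space $\Omega_{\ell^2}^{k,l}$ consists of sums of monomials $\eta\,dg_1\cdots dg_k\,g$ with $\eta\in\Omega^l(B)$. For each $m$, the $C^m$ norms of the coefficients must be square summable, and these $\ell^2$ norms define the topology. The space $\Omega_{\rm Ab}$ is the quotient by the closed span of graded commutators of finite sums. Its further quotient $\widetilde\Omega_{\rm Ab}$ kills the components with $k>l$ and the $d_B$-closed components with $k=l$.

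Put $D_t=A'_t+\nabla^G$ and $D'_t=A''_t+\nabla^G$, where $\nabla^G$ has noncommutative degree $k=1$. Let $D_t(r)=rD_t+(1-r)D'_t$ and $\delta_t=D_t-D'_t$. The supertrace $\operatorname{str}_\Psi$ takes values in $\Omega_{\rm Ab}$, and its part with $k=0$ is given by $\operatorname{Str}_\chi$. Then
$$\operatorname{CS}(D_t,D'_t)=-\int_0^1\operatorname{str}_\Psi\big(\delta_te^{-D_t(r)^2}\big)\,dr,$$
$$T(t)=-\int_0^1\operatorname{str}_\Psi N\Big(e^{-D_t(r)^2}+r(1-r)\int_0^1\big[\delta_t,e^{-sD_t(r)^2}\delta_te^{-(1-s)D_t(r)^2}\big]ds\Big)dr.$$
The form $\operatorname{CS}^{\ker\Delta}$ is given by the first formula for the induced connections on $\ker\Delta$; this fixes our sign convention. With $\nabla^{\ker\Delta}(r)$ their interpolation, put
$$T_\infty=\int_0^1\operatorname{str}_\Psi Ne^{-\nabla^{\ker\Delta}(r)^2}dr,$$
$$T_0=-\frac n2\int_Z\chi\,e(TZ)\int_0^1\operatorname{tr}e^{-(r\nabla^F+(1-r)\nabla^{F,*}+\nabla^G)^2}dr.$$
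The torsion form is
$$T=\int_0^\infty\big(T(t)+T_\infty-(T_0+T_\infty)w(t)\big)\frac{dt}t.$$

**Lemma 5.** *If $G$ is infinite, then $\Omega_{\rm Ab}^{k,l}=0$ for all $k\ge1$.*

*Proof.* Finite sums are dense, so it suffices to treat $\xi=\eta\,dg_1\cdots dg_k\,g$. For $h\in G$, the difference $\xi-h\xi h^{-1}$ is a commutator. The Leibniz rule gives
$$\begin{aligned}h\,dg_1\cdots dg_k={}&d(hg_1)\,dg_2\cdots dg_k+\sum_{i=1}^{k-1}(-1)^i\,dh\,dg_1\cdots d(g_ig_{i+1})\cdots dg_k\\&+(-1)^k\,dh\,dg_1\cdots dg_{k-1}\,g_k.\end{aligned}$$
So $h\xi h^{-1}$ is a sum of at most $k+1$ monomials with coefficients $\pm h^*\eta$. Each begins with $dh$ or $d(hg_1)$.

Since $G$ is infinite, for any $J$ we can choose $h_1,\dots,h_J$ with the sets $\{h_j,h_jg_1\}$ pairwise disjoint. Different conjugates then share no monomials. As $G$ acts isometrically on $B$,
$$\Big\|\frac1J\sum_{j=1}^Jh_j\xi h_j^{-1}\Big\|_{\ell^2,C^m}\le \frac{C_m(k+1)}{\sqrt J}\|\eta\|_{C^m}\longrightarrow0.$$
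Hence $\xi$ lies in the closed span of commutators. ∎

We may therefore set $\nabla^G=0$ in all the formulas above. Moreover, $g^*\eta-\eta=[g,\eta g^{-1}]$, so the inclusion of $\Omega(B)$ induces a continuous chain map $\mathcal A\to\Omega_{\rm Ab}$. It suffices to compute in $\mathcal A$.

Put $u=4r(1-r)$. Flatness gives $D_t(r)^2=-uX_t^2$, and $\delta_t=-2X_t$. Consequently
$$T(t)=-\int_0^1\operatorname{Str}N(1+2uX_t^2)e^{uX_t^2}\,dr=-\int_0^1\operatorname{Str}Nf'(\sqrt u\,X_t)\,dr.$$
If $N_B$ is the form degree on $B$, then $\sqrt u\,X_t=u^{N_B/2}X_{ut}u^{-N_B/2}$. Hence
$$T(t)^{[2j]}=-2\int_0^1u^j\beta_{ut}^{[2j]}\,dr.\tag{14}$$

The interpolated connections on $F$ and $\ker\Delta$ have curvatures $-u(\psi/2)^2$ and $-u(P\omega P)^2$, since their endpoints are flat. Using $\operatorname{tr}\psi^{2j}=0$ for $j\ge1$ and (12), we get $T_0=-2\beta_0$ and $T_\infty=2\beta_\infty$. With $c_j=2\int_0^1u^j\,dr$, the component of degree $2j+1$ of the right side of (3) is
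$$c_j(\alpha_0-\alpha_\infty)^{[2j+1]}.$$

For each continuous seminorm on $\widetilde{\mathcal A}$, the integral $\int_0^\infty\|\beta_{ut}^{[2j]}\|\,dt/t$ is finite by Theorem A. It is independent of $u>0$. So (14) and Fubini's theorem give absolute convergence, and
$$T^{[2j]}=c_j\mathcal T^{[2j]}\qquad\text{in }\widetilde{\mathcal A}.$$
Now (3) follows from part 3 of Theorem A.

Under determinant class, the same argument applies in $\mathcal A$ to the integrand of (1). The only additional term is a multiple of $w(ut)-w(t)$. It satisfies $\int_0^\infty|w(ut)-w(t)|\,dt/t\le C|\log u|$, which is integrable in $r$. ∎

## 6. Proof of Theorem C

Apply our construction to $G/G_i$ acting on $M/G_i$, and mark the resulting objects by $i$. Here $\operatorname{Str}$ is the integral of the pointwise supertrace over the fibres of $M_0\to B$. Thus
$$\mathcal T_i=\mathcal T_{\rm BL}(M/G_i)/[G:G_i].$$
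Let $\|\cdot\|$ be a $C^m$ norm on $\Omega(B)$ modulo locally constant functions.

**Bounded times.** Heat kernels on $M/G_i$ are obtained by summing those on $M$ over $G_i$. The least fibrewise displacement $r_i$ of a nontrivial element of $G_i$ tends to infinity. By (F1), for $0<t\le T$,
$$\|\beta_{i,t}-\beta_t\|+|\tau_i(e^{-t\Delta_i})-\tau(e^{-t\Delta})|\le C_Te^{-c_Tr_i^2/t}.\tag{15}$$
Hence $\int_0^T\|\beta_{i,t}-\beta_t\|\,dt/t\to0$ for every $T$.

The Laplace transforms of $\nu_i$ also converge to that of $\nu$. Therefore $\nu_i([0,1])$ is bounded and
$$\limsup_i\nu_i([0,\varepsilon])\le\nu([0,\varepsilon]).\tag{16}$$

**Uniformity.** The constants in Section 3 depend only on the geometry of $M_0$ and on $\|(1+\Delta_i/4)^{-1/2}\|_\ell$. This norm is bounded in $i$ by (15). Lemma 1 is here the Poincaré inequality on the fixed manifold $B$. So the proof of Theorem A gives
$$\|\beta_{i,t}\|\le C\rho_i(t)\qquad(t\ge1),$$
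with $C$ independent of $i$. By (2), for $0<\varepsilon<1$ and $T\ge1$,
$$\int_T^\infty\|\beta_{i,t}\|\frac{dt}t\le C'\big(\nu_i((0,\varepsilon])+(T\varepsilon)^{-1/2}\big).\tag{17}$$

**Small eigenvalues.** We use Jaikin-Zapirain's extension [J] of Lück's approximation theorem. For a matrix over $\mathbb C[G]$, the kernel dimensions of its reductions modulo $G_i$, divided by $[G:G_i]$, converge to the von Neumann dimension of its $\ell^2$-kernel.

The cellular cochain complex of $Z_x$ with coefficients in $F$ is given by such matrices. By the $L^2$ de Rham theorem [S, Theorem 3.1], its $\ell^2$ completion is boundedly chain homotopy equivalent to the $L^2$ de Rham complex. The normalized twisted Betti numbers therefore converge. They are locally constant on $B$, so $\nu_i(\{0\})\to\nu(\{0\})$.

Subtracting this from (16) gives
$$\limsup_i\nu_i((0,\varepsilon])\le\nu((0,\varepsilon]).$$
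Combining (15), (17) and the same tail bound for $\beta_t$, we obtain
$$\limsup_i\|\mathcal T_i-\mathcal T\|\le C''\big(\nu((0,\varepsilon])+(T\varepsilon)^{-1/2}\big).$$
Let $T\to\infty$, and then $\varepsilon\to0$. ∎

## 7. The quotient by closed 0-forms is necessary

Let $G=(\mathbb Z/2)\wr\mathbb Z$. By Grigorchuk and Żuk [GZ], it has generators $x,y$ such that the spectral measure $\mu$ of
$$A=x+x^{-1}+y+y^{-1}$$
has a set of atoms dense in $[-4,4]$. The function $s\mapsto\int\log|\lambda-s|\,d\mu(\lambda)$ is upper semicontinuous and equals $-\infty$ at each atom. By Baire's theorem, it also equals $-\infty$ at some $s=4\cos\theta\in(-4,4)$ that is not an atom.

Take a wedge of $S^2$ and three circles labelled $x,y,z$. Attach a 3-cell along
$$x+x^{-1}+y+y^{-1}-2(z+z^{-1})\in\mathbb Z[\pi_1]=\pi_2.$$
Use the $G$-covering given by $z\mapsto1$, and the flat unitary line bundle with holonomies $1,1,e^{i\theta}$. In the $\ell^2$-cochain complex, $d_0$ is bounded below, $d_1=d_3=0$, and $d_2=A-s$.

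Let $M_0$ be the boundary of an oriented 8-dimensional thickening of this complex, with handles of index at most 3. Let $M$ be its $G$-covering and $B$ a point. The thickening is obtained from $M_0$, up to homotopy, by attaching cells of dimension at least 5.

The spectral density near zero is a chain homotopy invariant up to dilation [GS]. By this fact, [S] and Hodge duality, the de Rham differentials $d_j$ have closed range for $j\ne2,4$. The differentials $d_2$ and $d_4$ have the same nonzero spectral measure, and its logarithmic integral diverges. Formula (13) gives
$$\beta_t-\beta_\infty=-\tau\big(e^{-td_2^*d_2/4}\big|_{(\ker d_2)^\perp}\big)+O(\rho(t)).$$
So (1) diverges in $\mathcal A=\mathbb C$. By (14), the integral defining $T$ diverges as well, as one sees by applying the continuous trace that takes the coefficient of the identity of $G$.

Taking the product of this example with any bundle with closed connected fibres gives examples over arbitrary closed bases that are not of determinant class. Theorems A and B apply to all of them. The torsion constructions of [HL], [AGS], [SS1] and [SS2] do not.
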